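\documentclass{elsart}
\usepackage{amssymb}

\newtheorem{The}{Theorem}[section]
\newtheorem{Deff}[The]{Definition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Exa}[The]{Example}
\newtheorem{Cla}[The]{Claim}

\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\BS}{\mathcal{B}\Sigma}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\arb}{[\mathrm{arb}]}
\newcommand{\reg}{[\mathrm{reg}]}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\noi}{\noindent}
\newcommand{\proo}{\noi {\bf Proof.} }
\newcommand{\ep}{\hfill $\square$}

\begin{document}
\begin{frontmatter}

\title{\bf CRANE BEACH AND STRAUBING PROPERTIES \\
IN THE QUANTIFIER ALTERNATION HIERARCHY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noi A fragment of first order logic has the Crane Beach property if, on
languages with a neutral letter, arbitrary numerical predicates give it no
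more power than the order alone. We determine the levels of the quantifier
alternation hierarchy which have this property: it holds for $\Si_2$ and for
its Boolean closure $\BS_2$, and it fails from $\Si_3$ on. We then prove
Straubing's conjecture for $\Si_2$, $\BS_2$ and $\Si_3$, without assuming a
neutral letter: a regular language defined at one of these levels with
arbitrary numerical predicates is defined at the same level with regular ones.
\end{abstract}

\end{frontmatter}

\section{Introduction}

McNaughton and Papert showed that first order sentences over words, using only
the order of positions, define exactly the star-free languages \cite{mp}.
Thomas then related the number of quantifier alternations to the dot-depth
hierarchy \cite{tho}. When arbitrary relations between positions, called
numerical predicates, are allowed, the same logic defines the circuit class
$AC^0$ \cite{imm}. The level $\Si_k$ then corresponds to circuits of polynomial
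size and depth $k+1$ whose gates next to the inputs have bounded fan-in. Two
properties express that, for a fragment $\FF$, these additional predicates are
useless on a natural class of languages.

The {\it Straubing property} says that a regular language defined in $\FF$ with
arbitrary numerical predicates is defined in $\FF$ with regular ones.
Barrington, Compton, Straubing and Th\'erien proved it for the whole of first
order logic \cite{bcst}. The central conjecture of Straubing \cite{str94}
asserts it in particular for every level of the alternation hierarchy.

The {\it Crane Beach property} says that a language with a neutral letter,
regular or not, which is defined in $\FF$ with arbitrary numerical predicates
is defined in $\FF$ with the order alone. Barrington, Immerman, Lautemann,
Schweikardt and Th\'erien proved that it holds for the Boolean closure $\BS_1$
of $\Si_1$, and fails for first order logic \cite{bilst}. This raises the
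problem of finding the level at which it breaks down.

The Straubing property is known for $\Si_1$ and $\BS_1$
\cite{str94,mpt,str01}. The closest work to ours is that of Barloy, Cadilhac,
Paperman and Zeume \cite{bcpz}. They treated $\Si_2$ for languages which
{\it both} are regular and have a neutral letter. As far as we know, each of
the two properties has remained open for $\Si_2$, and even this common special
case has remained open for $\BS_2$ and $\Si_3$. We prove the following results.
\begin{itemize}
\item The Crane Beach property holds for $\Si_2$, $\Pi_2$ and $\BS_2$. It fails
for $\Si_3$, $\Pi_3$ and all higher levels. Thus the problem is settled for all
the levels $\Si_k$, $\Pi_k$, $\BS_k$.
\item The Straubing property holds for $\Si_2$, $\Pi_2$, $\BS_2$, $\Si_3$ and
$\Pi_3$. We do not settle it for higher levels.
\end{itemize}

The idea comes from Finkel's proof \cite{fin} that the locally finite
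$\omega$-languages of Ressayre \cite{res} are not closed under intersection.
There a word is padded with a letter carrying no information, and the padding
provides indiscernibles above finitely many parameters. An element is then
either determined by the parameters or can be moved in unboundedly many ways.
A polynomial count shows that few letters are determined. As the sentence is
universal, it stays true when the other letters are dropped.

We follow this plan for finite words, the parameters being the witnesses of the
existential quantifiers. These witnesses change with the way the word is
padded, so we replace Ramsey's theorem by a density argument. It shows that the
witnesses hold only a bounded number of letters in place, and that all the other
letters can be erased.

Section 2 contains the definitions and the example at level three. Section 3
deals with languages having a neutral letter, and section 4 with regular
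languages.

\section{Definitions and examples}
\subsection{Definitions}

A word of length $N\geq 1$ is a structure on $[N]=\{1,\ldots,N\}$ with a unary
predicate for each letter. The empty word is disregarded throughout. A
{\it numerical predicate} assigns to each $N$ a relation of some fixed arity on
$[N]$. It is {\it regular} if it is first order definable from $<$ and the
congruences $x\equiv i \pmod d$.

A formula is $\Si_k$ if it is equivalent to a prenex formula with at most $k$
blocks of quantifiers, beginning with a possibly empty existential block. The
negations of these formulas form $\Pi_k$, and their Boolean combinations form
$\BS_k$. Each such fragment $\FF$ is closed under $\wedge$ and $\vee$. We write
$\FF\arb$, $\FF\reg$ or $\FF[<]$ according to the numerical predicates allowed,
both for sentences and for the languages they define. A letter is {\it neutral}
for $L$ if inserting it anywhere in a word does not affect membership in $L$.

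A {\it $c$-condition} is a condition on the letters found at $c$ or fewer fixed
positions. Expanding the quantifiers gives the following facts for a prenex
sentence with at most $c$ quantifiers, on words of length $N$.
\begin{itemize}
\item A $\Si_2\arb$ sentence is a disjunction of at most $N^c$ conjunctions of
$c$-conditions.
\item A $\Si_3\arb$ sentence is a disjunction of at most $N^c$ negations of such
disjunctions.
\end{itemize}

To treat both properties together we use paths. Fix a finite directed graph
with set of edges $\Ga$, in which every vertex $p$ has a distinguished loop
$1_p$. A {\it path} is a nonempty word of consecutive edges. It is {\it closed}
if its two endpoints coincide. A set $L$ of paths is {\it stable} if inserting
distinguished loops in a path does not affect membership in $L$. We write $L^-$
for the set of paths outside $L$. A sentence {\it describes} $L$ if it is true
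on $L$ and false on $L^-$. Thus a language with a neutral letter is a stable set
of paths in a graph with one vertex.

\begin{Deff}
An erasure of a path is a subword (that is, a subsequence) which is a path with
the same endpoints.

A bracketed path $U$ is a path with a set of nonempty intervals of positions,
called brackets. Each bracket carries a closed path, and any two are nested or
disjoint. The depth of $U$ is the largest number of brackets containing a same
position.

For a set $J$ of brackets, $U-J$ is obtained by deleting the letters inside the
brackets of $J$. Its brackets are the nonempty traces of those of $U$. The
erasures of a bracketed path $U$ are, by definition, only the nonempty
bracketed paths $U-J$.
\end{Deff}

\begin{Deff}
Let $m\geq 1$. A chain is a finite sequence of sets of paths. Every path,
bracketed or not, satisfies the empty chain. It satisfies $(X_1,\ldots,X_r)$ at
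level $m$ if every set of at most $m$ of its positions, called marks, is kept by
some erasure which lies in $X_1$ and satisfies $(X_2,\ldots,X_r)$ at level $m$.

We denote by $\cl_m(X)$ the set of unbracketed paths which satisfy $(X)$ at
level $m$.
\end{Deff}

\noi Clearly $X\subseteq \cl_m(X)$. Satisfaction of a chain is preserved when
the level is lowered, and when brackets are added to a bracketed path.

\subsection{An example at level three}

The next example is of the kind used in \cite{bilst}: it rests on the ability of
$AC^0$ to count up to $\log N$, see \cite{fkps}. We give the proof in order to
count the alternations.

\begin{Exa}\label{counter}
Let $K$ be the set of words over $\{0,1,\#,\diamond\}$ which, once the letters
$\diamond$ are deleted, read $\#b_0\#b_1\#\ldots\#b_{2^j-1}\#$ for some
$j\geq 1$, where $b_i$ is $i$ written with $j$ binary digits. Then $K$ has a
neutral letter, is not regular, and belongs to $\Pi_3\arb$.
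\end{Exa}

\proo The letter $\diamond$ is neutral. The words of $K$ without $\diamond$ have
lengths $(j+1)2^j+1$, so $K$ is not regular.

Let $1\leq i\leq\log_2N$. A random map $[N]\rightarrow[i]$ is injective on a
given set of at most $i$ elements with probability at least
$i!/i^i\geq N^{-2}$. As $2^N(1-N^{-2})^{N^3}<1$, there are $N^3$ maps such that
on every such set one of them is injective. We index them by triples of
positions and record them in a numerical predicate. For $i\leq\log_2N$, the
statement ``at most $i$ digits lie between $x$ and $y$'' is now $\Si_2$: some
map of the list separates any two of these digits. So ``exactly $i$ digits'' is
$\BS_2$.

Call block the sequence of digits between two successive letters $\#$. Then $K$
is defined by the following conditions.
\begin{enumerate}
\item There is a digit, every digit lies in a block, and no block is empty.
\item Every block has at most $\log_2N$ digits. For each $i\leq \log_2N$, if
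some block has at most $i$ digits then all of them do.
\item The first block contains no $1$, and a block contains no $0$ exactly when
it is the last one.
\item If $x$ and $y$ are the $i$-th digits of a block and of the next one, they
differ exactly when no $0$ follows $x$ in its block.
\end{enumerate}
The bound in (2) holds on $K$ because $2^j\leq N$. Each condition is a universal
quantification of a $\BS_2$ formula, hence is $\Pi_3$. \ep

The languages defined with $<$ alone are regular. So $K$ and its complement
refute the Crane Beach property for $\Pi_3$, $\Si_3$ and every higher level.

\section{Languages with a neutral letter}

\begin{The}\label{crane}
Let $\FF$ be $\Si_2$, $\Pi_2$ or $\BS_2$. Every language of $\FF\arb$ which has
a neutral letter belongs to $\FF[<]$.
\end{The}

\noi The proof takes three lemmas. We state them for an arbitrary graph, since
they will be used again in section 4.

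\begin{Lem}\label{higman}
For every set $X$ of paths and every $m$, the language $\cl_m(X)$ belongs to
$\Pi_2[<]$.
\end{Lem}

\proo Fix two vertices $p,p'$ and an integer $j\leq m$. Consider the words with
$j$ marked positions having a subword which contains the marks and is a path of
$X$ from $p$ to $p'$. Their set is closed under insertion of unmarked letters.
By Higman's lemma \cite{hig}, every set of words over a finite alphabet has
finitely many minimal elements for the subword order. An embedding between two
words with $j$ marks matches the marks in order. So our set is defined by an
existential formula $\psi_j(x_1,\ldots,x_j)$, which says that one of the minimal
words occurs with its marks at $x_1<\ldots<x_j$.

A path from $p$ to $p'$ is in $\cl_m(X)$ if and only if, for each $j\leq m$, all
increasing $j$-tuples satisfy $\psi_j$. This is a $\Pi_2[<]$ condition, and so
is being a path from $p$ to $p'$. We take the union over $p,p'$. \ep

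We now define the padding. Let $U$ be a bracketed path of depth at most $h$ with
$n$ brackets. Let $B$ be an integer, $x\in[B]^n$ a tuple indexed by the
brackets, and $J$ a set of brackets. We process the brackets from the innermost
ones outwards. When the bracket $\beta$ is reached, its content has become a
path $w$, closed at some vertex $p$. We replace $w$ by a {\it zone} of $B$
consecutive {\it slots} of length $|w|$. If $\beta\notin J$, slot number
$x_\beta$ contains $w$. All the remaining slots are filled with $1_p$.

Call $W(x,J)$ the resulting path. It is obtained from $U-J$ by inserting
distinguished loops. Its length is at most $|U|B^h$, and depends neither on $x$
nor on $J$.

In the next proof, the choice of $Z$ is the blockwise density argument of
\cite{glmwz}. The final comparison of words is the method of limits of
\cite{hjp}, which is also used in \cite{bcpz}.

\begin{Lem}\label{pad}
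Let $c,h,\kappa\geq1$ and $m=2(ch+1)(\kappa+1)$. Let $U$ have depth at most $h$,
and let $B$ be large enough in terms of $U$ and $c$. Let $J$ be a set of
brackets, and let $f$ be a disjunction of at most $B^\kappa$ conjunctions of
$c$-conditions. Then all $x\in[B]^n$, except a fraction at most $1/B$, have the
following property.

If $f$ accepts $W(x,J)$, there is a set $Z$ of at most $m$ brackets such that
$f$ accepts $W(x,J\cup J')$ for every $J'$ disjoint from $Z$.
\end{Lem}

\proo Suppose not. Then there are a conjunction $g$ of $f$ and a set $X$ of more
than $B^{n-\kappa-1}$ exceptional tuples such that $g$ accepts $W(x,J)$ for all
$x\in X$. Put $\varepsilon=1/(2(ch+1))$.

Choose a maximal set $Z$ of coordinates on which some value is taken by at least
$B^{-(1-\varepsilon)|Z|}|X|$ tuples of $X$. The empty set qualifies, so $Z$
exists. Let $X'$ be the set of these tuples. From $|X'|\leq B^{n-|Z|}$ we get
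$\varepsilon|Z|\leq\kappa+1$, that is, $|Z|\leq m$. By maximality, on a nonempty
set $I$ disjoint from $Z$, each value is taken by fewer than
$B^{-(1-\varepsilon)|I|}|X'|$ tuples of $X'$.

Let $I$ be disjoint from $Z$ with $|I|\leq ch$, and let $\beta\notin I\cup Z$.
Say that $x\in X'$ is {\it pinned} by $(I,\beta)$ if, among the tuples of $X'$
which agree with $x$ on $I$, a fraction at least $1/c$ have a same value at
$\beta$. There are $B^{|I|}$ values on $I$, so the number of tuples pinned by
$(I,\beta)$ is at most
$$B^{|I|}\cdot c\,B^{-(1-\varepsilon)(|I|+1)}|X'|\leq c\,B^{-1/2}|X'|.$$
There are at most $n2^n$ pairs $(I,\beta)$. Hence, for large $B$, some $x\in X'$
is pinned by none of them.

Let $J'$ be disjoint from $Z$, and consider a $c$-condition of $g$. To read one
of its positions in $W(x,J\cup J')$, we go down through the zones. If the
position lies in slot $b$ of the zone of $\beta$, we stop and read a
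distinguished loop when $\beta\in J\cup J'$ or $x_\beta\neq b$. Otherwise we
continue inside the content of $\beta$. At most $h$ brackets are consulted.

Do this for all the positions of the condition. Let $I$ be the set of consulted
brackets outside $J\cup J'\cup Z$, so that $|I|\leq ch$. List the pairs
$(\beta,b)$, at most $c$ in number, at which a reading stopped with
$\beta\in J'\setminus J$. These $\beta$ are outside $I\cup Z$. As $x$ is not
pinned, some $x'\in X'$ agrees with $x$ on $I$ and has $x'_\beta\neq b$ for all
listed pairs. It also agrees with $x$ on $Z$. So every reading gives the same
letter in $W(x',J)$ as in $W(x,J\cup J')$.

The condition holds in $W(x',J)$, hence in $W(x,J\cup J')$. Thus $g$ accepts
this last word for every $J'$ disjoint from $Z$. This is absurd, since $x$ is
exceptional. \ep

\begin{Lem}\label{alt}
Let $L$ be a stable set of paths and let $h\geq1$.
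\begin{enumerate}
\item[a)] If a $\Si_2\arb$ sentence describes $L$, there is $m$ such that no
bracketed path of depth at most $h$ lying in $L$ satisfies $(L^-)$ at level $m$.
\item[b)] If a Boolean combination of $r$ sentences of $\Si_2\arb$ describes
$L$, there is $m$ such that no bracketed path of depth at most $h$ satisfies at
level $m$ a chain of length $r+2$ whose terms alternate between $L$ and $L^-$.
\end{enumerate}
\end{Lem}

\proo In case a) put $r=1$. Let $c$ bound the number of quantifiers of the $r$
sentences, let $\kappa=ch+1$, and let $m$ be $r$ times the number given by Lemma
\ref{pad}. Suppose that $U$ is a counterexample, with $n$ brackets. For large
$B$ we have $(|U|B^h)^c\leq B^\kappa$ and $r2^n<B$. So a single $x$ has the
property of Lemma \ref{pad} for all the $r$ sentences and all the sets $J$. Let
$\tau(J)$ be the set of those sentences which are true in $W(x,J)$. By
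stability, $\tau(J)$ determines whether a nonempty $U-J$ is in $L$.

Start with $J_0=\emptyset$. Given $J_i$, let $Z$ be the union of the sets given
by Lemma \ref{pad} for the sentences of $\tau(J_i)$. In $U-J_i$, mark one letter
of each bracket of $Z$ which still contains a letter. The chain provides an
erasure $U-J_{i+1}$ which keeps these marks. We can write $J_{i+1}=J_i\cup J'$,
where each bracket of $J'$ meets $U-J_i$. Then $J'$ is disjoint from $Z$, so
$\tau(J_i)\subseteq\tau(J_{i+1})$.

In case a) this gives $U-J_1\in L$, a contradiction. In case b) the sets
$\tau(J_1),\ldots,\tau(J_{r+2})$ increase strictly, which is impossible inside a
set with $r$ elements. \ep

\noi {\bf Proof of Theorem \ref{crane}.} Take the graph with one vertex whose
edges are the letters, the neutral letter being distinguished. Put each letter
of a word in its own bracket. The depth is $1$ and the two notions of erasure
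coincide. So Lemma \ref{alt} applies to unbracketed words.

If $L\in\Si_2\arb$, then $\cl_m(L^-)$ is disjoint from $L$ for some $m$. Hence
it equals $L^-$, and $L\in\Si_2[<]$ by Lemma \ref{higman}. The case of $\Pi_2$
follows by complementation.

Let now $L\in\BS_2\arb$, with $r$ and $m$ as in Lemma \ref{alt} b). Put $L_i=L$
for even $i$ and $L_i=L^-$ for odd $i$. Let $G_0$ be the set of all paths and
$G_{i+1}=\cl_m(G_i\cap L_i)$. The paths of $G_i$ are those which satisfy
$(L_{i-1},\ldots,L_0)$ at level $m$, so $G_{r+2}=\emptyset$. Therefore the sets
$G_i\setminus G_{i+1}$, for $i\leq r+1$, cover all paths. Since
$G_i\setminus G_{i+1}$ is disjoint from $L_i$, we obtain
\begin{equation}\label{diff}
L=\bigcup_{i\leq r+1,\ i\ \mathrm{odd}}(G_i\setminus G_{i+1}).
\end{equation}
By Lemma \ref{higman} this language is in $\BS_2[<]$. \ep

\section{Regular languages}

\begin{The}\label{straubing}
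Let $\FF$ be $\Si_2$, $\Pi_2$, $\BS_2$, $\Si_3$ or $\Pi_3$. The regular
languages of $\FF\arb$ are exactly the languages of $\FF\reg$.
\end{The}

\noi We first work in a finite category. Its objects are the vertices of our
graph, $\Ga$ is its set of arrows, and the loops $1_p$ are its identities. We
compose from left to right, and call {\it value} of a path $u$ its composite
$\alpha(u)$. Adding a zero for undefined products and a new unit gives a monoid
$M=\Ga\cup\{0,1\}$. For $F\subseteq\Ga$, the set $L_F$ of paths with value in $F$
is stable.

We identify $(t_1,\ldots,t_r)\in\Ga^r$ with the chain
$(L_{\{t_1\}},\ldots,L_{\{t_r\}})$. These chains are multiplied componentwise,
and sets of them elementwise. For a fixed $r$, let $T_m(u)\subseteq\Ga^r$ be the
set of chains satisfied by $u$ at level $m$. Erasing separately in two
consecutive bracketed paths gives, by induction on $r$,
\begin{equation}\label{prod}
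T_m(U)\,T_m(V)\subseteq T_m(UV).
\end{equation}
For unbracketed paths we need a converse.

\begin{Lem}\label{split}
If a path $u_1\ldots u_\ell$, where the $u_i$ are paths, satisfies
$(L_{F_1},\ldots,L_{F_r})$ at level $\ell(m|\Ga|^r+1)$, then
$T_m(u_1)\ldots T_m(u_\ell)$ meets $F_1\times\ldots\times F_r$.
\end{Lem}

\proo We use induction on $r$, the case $r=0$ being trivial. In each $u_i$ mark
the first letter and, for each chain of $\Ga^r\setminus T_m(u_i)$, at most $m$
positions which witness its failure. We get an erasure with value in $F_1$ which
keeps the marks and satisfies the rest of the chain. Because first letters are
kept, it has the form $v_1\ldots v_\ell$, with $v_i$ an erasure of $u_i$. By
induction, the $v_i$ satisfy at level $m$ some chains $\bar t_i\in\Ga^{r-1}$
whose product is in $F_2\times\ldots\times F_r$. Finally
$(\alpha(v_i),\bar t_i)\in T_m(u_i)$, since otherwise $v_i$ could not keep the
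witness chosen for this chain. \ep

The next lemma allows us to pass from arbitrary erasures to brackets of bounded
depth. The chains, and the rule $E\mapsto E\,T\,E$ in its proof, are adapted
from the work of Place and Zeitoun on $\Si_2[<]$ \cite{pz19}.

\begin{Lem}\label{brackets}
For every $r$ there are $m_0,h\geq 1$ with the following property. If a path $u$
satisfies $\bar t\in\Ga^r$ at level $m_0$, then for every $m$ some bracketed
path of depth at most $h$, with the same value and the same set of letters as
$u$, satisfies $\bar t$ at level $m$.
\end{Lem}

\proo For $r=0$ we take $u$ itself. Let $r\geq1$, and let $m^-,h^-$ be the
constants for $r-1$.

Let $s\in M$ and let $u$ be a path with $s\alpha(u)\neq0$. Say that
$T\subseteq\Ga^r$ is {\it realizable} for $(s,u)$ if there is $h$ such that, for
every $m$, some bracketed path $U$ of depth at most $h$ has the same endpoints
and set of letters as $u$, and satisfies
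$$s\alpha(U)=s\alpha(u),\qquad T\subseteq T_m(U).$$
This condition involves only $s$, $T$, $\alpha(u)$ and the set of letters of
$u$. There are finitely many such data, so one $h$ serves in all realizable
cases. Subsets of realizable sets are realizable. By (\ref{prod}), if $T$ is
realizable for $(s,u)$ and $T'$ for $(s\alpha(u),u')$, then $TT'$ is realizable
for $(s,uu')$.

\begin{Cla}\label{site}
Let $z$ and $w$ be paths closed at $p$, such that every letter of $w$ occurs in
$z$ and $s\alpha(z)=s\neq0$. If $E=EE$ is realizable for $(s,z)$ and
$m'\geq m^-$, then $E\,T_{m'}(w)\,E$ is realizable for $(s,z)$.
\end{Cla}

\proo Fix $m$, and let $V$ realize $E$ at level $m+1$. If we select a position
of $V$ and remove the brackets containing it, we get a bracketed path which
satisfies all the chains of $E$ at level $m$. Indeed we may treat the selected
position as an additional mark at every step.

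Let $\bar y=(y_1,\ldots,y_r)\in T_{m'}(w)$. Some erasure of $w$ has value $y_1$
and satisfies $(y_2,\ldots,y_r)$ at level $m^-$. The lemma for $r-1$ gives a
bracketed path $Y$ of depth at most $h^-$ and value $y_1$, which uses only
letters of $z$ and satisfies $(y_2,\ldots,y_r)$ at level $m$. It is closed at
$p$.

We build a {\it site} for $\bar y$ from $|Y|$ consecutive copies of $V$.
\begin{itemize}
\item In the $i$-th copy, select an occurrence of the $i$-th letter of $Y$, and
remove the brackets containing it.
\item Put a new bracket, called a gap, around each maximal run of unselected
letters.
\item For each bracket of $Y$, put a bracket from the first to the last of the
corresponding selected letters.
\end{itemize}
The gaps carry closed paths, because both $Y$ and the site are paths closed at
$p$. Each remaining bracket of a copy of $V$ lies inside a gap. So the site is a
bracketed path, whose depth exceeds that of $V$ by at most $h^-+1$. Erasing its
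gaps gives $Y$.

Let $U$ consist of $V$, then $m+1$ sites for each $\bar y\in T_{m'}(w)$, then $V$
again. Its depth is bounded independently of $m$. As a word it is a power of
$V$, so it has the required letters and endpoints, and $s\alpha(U)=s$.

Let $\bar a,\bar b\in E$ and $\bar y\in T_{m'}(w)$, and take at most $m$ marks in
$U$. Some site for $\bar y$ has no mark. The part of $U$ to its left consists of
$k\geq1$ copies of $V$, each with at most one selected position, together with
additional brackets. By (\ref{prod}) this part satisfies at level $m$ every chain
of $E^k=E$, in particular $\bar a$. Likewise the part to the right satisfies
$\bar b$. Take the corresponding erasures of these two parts, keeping the marks,
and reduce the site to $Y$. The result has value $a_1y_1b_1$, and by
(\ref{prod}) it satisfies the rest of the chain $\bar a\,\bar y\,\bar b$. So
this chain is in $T_m(U)$. \ep

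We resume the proof of Lemma \ref{brackets}. We show by induction on $j$ that
there is a level $\lambda_j$ such that $T_{\lambda_j}(u)$ is realizable for
$(s,u)$ whenever $u$ has at most $j$ distinct letters and $s\alpha(u)\neq0$. The
case $s=1$, $j=|\Ga|$ gives the lemma. There is nothing to prove for $j=0$. Note
also that a path of length one satisfies only its constant chain, which it
realizes itself.

Let $u$ have exactly $j$ distinct letters. Write $u=u_1\ldots u_nu'$, where each
{\it block} $u_i$ is the shortest prefix of the remaining word which contains
the $j$ letters, and $u'$ is empty or has fewer letters. A block deprived of its
last letter has fewer than $j$ letters. Put $s_0=s$ and
$s_i=s\alpha(u_1\ldots u_i)$. By induction and Lemma \ref{split}, there is
$m'\geq m^-$, independent of $s$ and $u$, such that $T_{m'}(u_i)$ is realizable
for $(s_{i-1},u_i)$, and likewise for $u'$ if it is nonempty.

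Call {\it window} a factor $u_{i+1}\ldots u_{i'}$, with $i<i'$, such that
$s_i=s_{i'}$ and the set $E=T_{m'}(u_{i+1})\ldots T_{m'}(u_{i'})$ satisfies
$EE=E$. Its {\it kind} is $(s_i,E)$. A window is closed at the target of the
arrow $s_i$, and $E$ is realizable for it. There is a constant $R$ such that any
$R$ consecutive blocks contain a window. To see this, colour each pair $i<i'$ by
$s_i$, $s_{i'}$ and the above product, and take a monochromatic triangle by
Ramsey's theorem.

Read the blocks from the left. As long as $R$ blocks remain, take a window $z$
among the next $R$ of them. If some window of the same kind, with at most $R$
blocks, lies entirely to the right of $z$, take such a window $z'$ ending last
and continue after $z'$. Otherwise continue after $z$. No kind is used twice.
Hence $u$ is a product of boundedly many factors, each of which is a block, or
$u'$, or of the form $zwz'$. Here $w$ is nonempty, and $z,z'$ are windows of at
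most $R$ blocks and of a same kind $(s',E)$.

Apply Lemma \ref{split}, cutting $z$ and $z'$ into blocks and leaving $w$ whole.
For a large enough constant $\lambda_j\geq\lambda_{j-1}$, the set
$T_{\lambda_j}(u)$ is contained in the corresponding product of sets
$T_{m'}(u_i)$, $T_{m'}(u')$ and $E\,T_{m'}(w)\,E$. We have $s'\alpha(w)=s'$, so
$w$ is closed at the same vertex as $z$. By Claim \ref{site},
$E\,T_{m'}(w)\,E$ is realizable for $(s',z)$. It is then realizable for
$(s',zwz')$, since $zwz'$ has the same letters and endpoints as $z$ and also
fixes $s'$. So the whole product is realizable. \ep

For $\Si_3$ we use the switching lemma of H\aa stad \cite{has,bea}, in the
following form. There is a constant $C\geq1$ with this property. Take a DNF or a
CNF of width $k$. Leave each variable free with probability $\rho$, and otherwise
fix it uniformly, all choices being independent. Then, with probability at least
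$1-(C\rho k)^D$, the resulting function has a decision tree of depth at most $D$.

A coordinate is {\it sensitive} at a point of a Boolean function if flipping it
changes the value. The next lemma is a standard consequence of the switching
lemma, see \cite{lmn}.

\begin{Lem}\label{sens}
Fix $c,\kappa\geq1$ and $\delta>0$, and let $B$ be large. If $G$ is a conjunction
of at most $B^\kappa$ DNFs of width $c$ on $\{0,1\}^B$, then the fraction of
points with at least $\delta B$ sensitive coordinates is less than
$B^{-\kappa}/2$.
\end{Lem}

\proo Let $D=\lceil(\log_2B)^2\rceil$. Restrict first with $\rho=1/(2Cc)$.
Except with probability $B^\kappa2^{-D}$, the function $G$ becomes a CNF of width
$D$. Restrict again with $\rho=1/(2CD)$. Except with total probability
$(B^\kappa+1)2^{-D}$, no point of the restricted function has more than $D$
sensitive coordinates.

The combined restriction can be drawn by choosing a uniform point and,
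independently, freeing each coordinate with probability $1/(4C^2cD)$. If the
point has at least $\delta B$ sensitive coordinates and $B$ is large, then more
than $D$ of them are freed with probability at least $1/2$. So the fraction of
such points is at most $2(B^\kappa+1)2^{-D}$, which is less than $B^{-\kappa}/2$
for large $B$. \ep

Fix $F\subseteq\Ga$. For arrows $s,t$ with the same endpoints, write $s\leq t$ if
$asb\in F$ implies $atb\in F$ for all arrows $a,b$. This preorder is compatible
with composition. Let $m_0,h$ be given by Lemma \ref{brackets} for $r=1$. For an
idempotent arrow $e$, put $H_e=\cl_{m_0}(L_{\{e\}})$.

\begin{Lem}\label{ineq}
If a $\Si_3\arb$ sentence describes $L_F$, then $e\leq e\,\alpha(u)\,e$ for every
idempotent arrow $e$ and every $u\in H_e$.
\end{Lem}

\proo Let $t=\alpha(u)$, which has the same endpoints as $e$. Suppose that
$aeb\in F$ and $aeteb\notin F$. Let $c$ bound the number of quantifiers of the
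sentence, let $\kappa=c(h+1)+1$, and let $m$ be given by Lemma \ref{pad}. By
Lemma \ref{brackets}, some bracketed path $U$ of value $t$ and depth at most $h$
satisfies the chain $(e)$ at level $m$. Let $n$ be its number of brackets, put
$\delta=2^{-n-2}$, and take $B$ large.

Let $\mu$ be the distribution of $W(x,J)$, where $x$ is uniform and $J$ is chosen
independently and uniformly among the sets such that $U-J$ is a path of value
$e$. Draw $w_1,\ldots,w_B$ independently from $\mu$. The path
$aw_1\ldots w_Bb$ is in $L_F$, and its length $N$ satisfies $N^c\leq B^\kappa$.
So some disjunct $g$ of the sentence accepts it with probability at least
$B^{-\kappa}$. The negation of $g$ is a disjunction of at most $B^\kappa$
conjunctions of $c$-conditions.

Fix $i$ with $1<i<B$, and fix all the $w_k$ with $k\neq i$. View $\neg g$ as a
function $f$ of the $i$-th factor. Since $aeteb\notin F$, the function $f$ accepts
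$W(x,\emptyset)$ for all $x$. For at least half of the tuples $x$, Lemma
\ref{pad} gives a set $Z$. Marking a letter in each bracket of $Z$, we find $J$
disjoint from $Z$ such that $U-J$ has value $e$, and $f$ accepts $W(x,J)$. So $f$
accepts a word drawn from $\mu$ with probability at least $2^{-n-1}=2\delta$.

Draw further independent words $w'_1,\ldots,w'_B$ from $\mu$. Given
$w_1,\ldots,w_B$, the $B-2$ events ``$g$ rejects when $w_i$ alone is replaced by
$w'_i$'' are independent, and each has probability at least $2\delta$. For large
$B$, at least $\delta B$ of them occur with probability at least $1/2$. Hence,
with probability at least $B^{-\kappa}/2$, the word $aw_1\ldots w_Bb$ is accepted
by $g$ and at least $\delta B$ single replacements make $g$ reject.

The same experiment can be done by drawing independent words $w_i^0,w_i^1$ from
$\mu$ and a uniform $\xi\in\{0,1\}^B$, and putting $w_i=w_i^{\xi_i}$ and
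$w'_i=w_i^{1-\xi_i}$. So, for some choice of the words $w_i^0,w_i^1$, the function
$$G(\xi)=g(aw_1^{\xi_1}\ldots w_B^{\xi_B}b)$$
has at least $\delta B$ sensitive coordinates on a fraction at least
$B^{-\kappa}/2$ of the points. But each letter of this word depends on at most
one $\xi_i$, so $G$ is a conjunction of at most $B^\kappa$ DNFs of width $c$.
This contradicts Lemma \ref{sens}. \ep

\begin{Lem}\label{cat}
Let $\FF$ be $\Si_2$, $\BS_2$ or $\Si_3$. If a sentence of $\FF\arb$ describes
$L_F$, then so does a sentence of $\FF[<]$.
\end{Lem}

\proo

\noi {\bf The fragments $\Si_2$ and $\BS_2$.}
Consider one of the chains of Lemma \ref{alt}, for $L=L_F$. Suppose that a path
satisfies it at a sufficiently high level. By Lemma \ref{split} with $\ell=1$ and
Lemma \ref{brackets}, bracketed paths of the same value and of a fixed depth $h$
satisfy it at every level. So the conclusions of Lemma \ref{alt} also hold for
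unbracketed paths. As in the proof of Theorem \ref{crane}, we get
$L^-=\cl_m(L^-)$ in the first case and the equality (\ref{diff}) in the second.
We conclude by Lemma \ref{higman}.

\noi {\bf The fragment $\Si_3$.}
We argue as in the characterization of $\Si_3[<]$ in \cite{pz19}. For an arrow
$s$, let $K_{s,0}$ consist of the one-letter word $s$, and let
$$K_{s,j+1}=K_{s,j}\ \cup\ \bigcup_{s's''=s}K_{s',j}K_{s'',j}\ \cup\
K_{s,j}H_sK_{s,j},$$
the last term being present only if $s$ is idempotent. The class $\Si_3[<]$ is
closed under concatenation, as one can guess the cut and relativize the
quantifiers. So all these languages are in $\Si_3[<]$, by Lemma \ref{higman}. By
induction and Lemma \ref{ineq}, every word of $K_{s,j}$ is a path whose value $t$
satisfies $s\leq t$.

Simon's theorem \cite{sim} gives a number $j$, depending only on $M$, such that
every word has a factorization tree of height at most $j$ of the following form.
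The leaves are letters. Each inner node has either two children, or at least
three children having a same idempotent value. Since $L_{\{e\}}\subseteq H_e$,
induction on the height shows that every path of value $s$ is in $K_{s,j}$. Hence
$L_F=\bigcup_{s\in F}K_{s,j}$. \ep

\noi {\bf Proof of Theorem \ref{straubing}.} The languages of $\FF\reg$ are
regular and belong to $\FF\arb$. For the converse we may assume, by
complementation, that $\FF$ is $\Si_2$, $\BS_2$ or $\Si_3$. We use the classical
passage to the category of idempotents, see \cite{str85,pz20}.

Let $L\in\FF\arb$ be a regular language over $A$, recognized by a morphism $\eta$
into a finite monoid. Choose $d\geq1$ with $\eta(A^d)=\eta(A^{2d})$, and call this
semigroup $S$. Let the objects of the category be the idempotents of $S$. Its
arrows are the triples $(e,s,e')$ with $s\in eSe'$, composed by
$(e,s,e')(e',s',e'')=(e,ss',e'')$.

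For words $u,v$ over $A$, let $F(u,v)$ be the set of arrows $(e,s,e')$ such that
$\eta(u)s\eta(v)\in\eta(L)$. In a path, replace each arrow $(e,s,e')$ by a fixed
word of $A^d$ with image $s$, then add the prefix $u$ and the suffix $v$. The
resulting word is in $L$ exactly when the path is in $L_{F(u,v)}$. Each of its
positions can be coded by a position of the path and an index from a fixed finite
set, and its letter is determined by this index and the letter of the path.
Quantifiers over the indices are finite disjunctions or conjunctions. So a
sentence of $\FF\arb$ describes $L_{F(u,v)}$. By Lemma \ref{cat}, some sentence
$\varphi_{u,v}$ of $\FF[<]$ describes it too.

As $S=SS$, each element of $S$ is a product of $|S|+2$ elements of $S$. Two proper
prefixes of this product are equal, so the element can be written $geg'$ with
$g,g'\in S$ and $e\in S$ idempotent. Fix such a factorization for each element.
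Write a word $w$ of length at least $2d$ as $b_1\ldots b_nb'$, with $|b_i|=d$ and
$|b'|<d$, and let $\eta(b_i)=g_ie_ig'_i$. Let $\pi(w)$ be the path whose $i$-th
arrow, for $i<n$, is
$$(e_i,\ e_ig'_ig_{i+1}e_{i+1},\ e_{i+1}).$$
Then $w\in L$ if and only if $\pi(w)\models\varphi_{u,v}$, where $\eta(u)=g_1$ and
$\eta(v)=g'_n\eta(b')$.

Represent position $i$ of $\pi(w)$ by the first position of $b_i$. The set of
these positions is a regular numerical predicate. The letter of $\pi(w)$ there
depends on $2d$ consecutive letters of $w$, so it can be tested both by a
$\Si_1\reg$ and by a $\Pi_1\reg$ formula. These tests are absorbed in the
innermost block of quantifiers. Thus ``$\pi(w)\models\varphi_{u,v}$'' is
expressed in $\FF\reg$. The finitely many possibilities for $(b_1,b_n,b')$, and
the words of length less than $2d$, are each defined in $\Si_1\reg$. Hence
$L\in\FF\reg$. \ep

\begin{Rem}
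{\rm Suppose that the regular language $L$ has a neutral letter. Then all the
elements of its syntactic monoid are images of words of a same length. We may
therefore apply Lemma \ref{cat} to this monoid, seen as a category with one
object, and pull the sentence back letter by letter. So $L\in\Si_3\arb$ implies
$L\in\Si_3[<]$. Example \ref{counter} shows that regularity cannot be dropped
from this statement, in contrast with Theorem \ref{crane}.}
\end{Rem}

\end{document}
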